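# Energy bounds for Metropolis and Glauber dynamics of mean-field spin glasses on polynomial time scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulated annealing with single spin flips is the standard heuristic for maximizing a mixed $p$-spin Hamiltonian on $\{-1,1\}^N$. We prove that it does not pass the threshold ALG given by the extended Parisi formula. For any schedule with bounded inverse temperature, this holds during $cN/\log^2N$ sweeps for the heat-bath rule, and during $o(\sqrt N)$ sweeps for the Metropolis rule.

The proof starts from dimension-free bounds for the dependence of rejection on the current state. These bounds allow us to imitate the chain with only $cN$ gradient evaluations. We then show that no algorithm with this budget passes ALG, whether or not it depends stably on the disorder. Odd degrees are included.

## 1. Introduction

Simulated annealing [13] runs a Metropolis chain [14] while the temperature is lowered. Mean-field spin glasses are a basic test case for comparing it with other algorithms. Following Subag [21] and Montanari [15], El Alaoui, Montanari and Sellke [9] constructed message passing algorithms for an explicit energy level ALG, and they showed that no algorithm of the same incremental type does better. The value ALG can lie below the ground state energy, and it is conjectured to be the limit for all polynomial time algorithms.

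The main evidence for this conjecture concerns algorithms that depend stably on the disorder. The overlap gap property was used in [10, 11] to keep message passing, low degree polynomials and Langevin dynamics away from the ground state. Huang and Sellke [12] obtained the sharp bound ALG for even models and all overlap concentrated algorithms. This class contains gradient methods with a bounded number of iterations, and Langevin dynamics on bounded time intervals. For pure spherical models, see also [18, 19].

Simulated annealing is not known to belong to this class. Its decisions are discontinuous in the disorder, and there is a heuristic reason to expect instability. If two copies differ in a fraction $\delta$ of the spins, their local fields differ by about $\sqrt\delta$. Under common random numbers they should then separate at rate $\sqrt\delta$, which is not Lipschitz in $\delta$. The slow mixing results of [4] concern worst-case initial states, and the equations in [7] describe the Sherrington–Kirkpatrick model during a bounded number of sweeps. To our knowledge, it has been open whether single spin dynamics can pass ALG, even within a bounded number of sweeps.

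We show that they cannot do so within polynomially many sweeps, with the exponents stated in the abstract. Our starting point is an idea of Eberle [8]. Two Metropolis chains with common proposals and common uniform variables can be compared through the dependence of their acceptance probabilities on the current state, and this dependence can be bounded independently of the dimension. In [8] this yields Wasserstein contractivity for log-concave targets. We do not expect contractivity in a spin glass. Instead, we compare the chain with a second one whose decisions use gradients at *outdated* states. The second chain needs few gradient evaluations, and we prove a sharp bound for all algorithms of that kind.

The rest of this section describes the setup and the results. Section 2 contains the estimates for acceptance probabilities. The bound for algorithms with few gradient evaluations is derived in Sections 3 and 4. Section 5 gives a higher order imitation of the heat-bath chain, and the main results are proved in Section 6.

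### 1.1. Simulated annealing for mixed $p$-spin models

Fix a polynomial $\xi(t)=\sum_{p=2}^P\xi_pt^p$ with $\xi_p\ge0$ and $\xi_P>0$. Let $G=(G_{i_1\ldots i_p})$ be a family of independent standard normal variables, and set

$$H(x)=\sum_{p=2}^P\frac{\sqrt{\xi_p}}{N^{(p-1)/2}}\sum_{i_1,\ldots,i_p=1}^NG_{i_1\ldots i_p}x_{i_1}\cdots x_{i_p},\qquad x\in\mathbb R^N. \tag{1.1}$$

The aim is to maximize $H$ on $\Sigma=\{-1,1\}^N$. For $x\in\Sigma$, let $x^i$ be obtained by flipping spin $i$, and let $\Delta_i(x)=H(x)-H(x^i)$.

Let $B,T\ge1$, and let $\beta:[0,T]\to[0,B]$ be a measurable schedule that does not depend on $G$. The *annealing process* $(X_t)_{0\le t\le T}$ attaches a Poisson clock of rate one to each spin. If clock $i$ rings at time $t$ and the state is $x$, the flip is accepted with probability $\alpha(\beta(t)\Delta_i(x))$. The Metropolis rule and the heat-bath (Glauber) rule are

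$$\alpha^{\rm M}(u)=e^{-u^+},\qquad \alpha^{\rm HB}(u)=\frac1{1+e^u}.$$

One unit of time is one sweep, that is, about $N$ updates. Probabilities refer to the disorder and the dynamics together. Constants $c,C\in(0,\infty)$ depend only on $\xi$ and, where it occurs, on $\varepsilon$. The letter $Z$ denotes a standard normal variable.

### 1.2. The algorithmic threshold

Let $\gamma:[0,1)\to[0,\infty)$ be a step function, not necessarily monotone. Define $F_\gamma(1,y)=|y|$. If $\gamma\equiv\gamma_0$ on $[\tau,\tau')$, set

$$F_\gamma(\tau,y)=\frac1{\gamma_0}\log\mathbb E\exp\Big(\gamma_0F_\gamma\big(\tau',y+\sqrt{\xi'(\tau')-\xi'(\tau)}\,Z\big)\Big), \tag{1.2}$$

which is read as an expectation if $\gamma_0=0$. This is the solution of the zero temperature Parisi equation, and it is 1-Lipschitz in $y$. Let

$$\mathcal P(\gamma)=F_\gamma(0,0)-\frac12\int_0^1\tau\,\xi''(\tau)\gamma(\tau)\,d\tau,\qquad \mathrm{ALG}=\inf_\gamma\mathcal P(\gamma). \tag{1.3}$$

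This is the threshold of [9, 12], where $\mathcal P$ is extended from step functions by continuity. The infimum over nondecreasing $\gamma$ is the limit OPT of $\max_\Sigma H/N$; see [3]. Only (1.2) and (1.3) are used in the proofs of our theorems.

### 1.3. Bounds for acceptance probabilities

If the gradient is known at an earlier state $z$, then $\Delta_i(x)$ can be estimated by $2x_i\partial_iH(z)$. The resulting error is controlled by

$$L=\max_{x,z\in\Sigma}\ \frac{\sum_{i=1}^N\big(\Delta_i(x)-2x_i\partial_iH(z)\big)^2}{1+|x-z|^2}.$$

**Proposition 1.1** (Dependence of rejection on the current state). *We have $\mathbb E[L]\le C$, uniformly in $N$. If $\log\alpha$ is 1-Lipschitz, then for all $x,z\in\Sigma$ and $\beta\ge0$,*

$$\frac1N\sum_{i=1}^N\Big|\log\alpha\big(\beta\Delta_i(x)\big)-\log\alpha\big(2\beta x_i\partial_iH(z)\big)\Big|^2\le\beta^2L\,\frac{1+|x-z|^2}N .$$

This applies to both rules. For the heat-bath rule, a Gaussian error in $\Delta_i(x)$ can be compensated to very high order. An approximate deconvolution of the logistic function was used for minibatch sampling in [17].

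**Proposition 1.2** (Compensation of Gaussian errors). *Let $j\in\mathbb N$ and $0\le v\le1/(8j)$. There is a continuous function $\alpha_v:\mathbb R\to[0,1]$ such that*

$$\big|\mathbb E[\alpha_v(u+\sqrt v\,Z)]-\alpha^{\rm HB}(u)\big|\le6\cdot8^{-j}\qquad\text{for all }u\in\mathbb R.$$

Both propositions are proved in Section 2.

### 1.4. Algorithms with few gradient evaluations

**Definition 1.3.** A *$k$-query algorithm* chooses points $x_1,\ldots,x_k\in\mathbb R^N$ one after another, receives $H(x_t)$ and $\nabla H(x_t)$ after choosing $x_t$, and finally returns a point of $\Sigma$. Each choice is an arbitrary measurable function of the earlier answers and of a random seed independent of $G$.

**Theorem 1.4** (Threshold for query algorithms). *For every $\varepsilon>0$ there are $c,C$ such that the output $x$ of any $k$-query algorithm with $k\le cN$ satisfies*

$$\mathbb P\big[H(x)>N(\mathrm{ALG}+\varepsilon)\big]\le Ce^{-cN}.$$

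The proof is given in Section 4.

**Remark 1.5.** No regularity and no bound on computing time are assumed. The level ALG cannot be lowered when the variational problem in [9] has a minimizer: in that case the algorithm given there approaches ALG with a bounded number of gradient evaluations, followed by rounding.

### 1.5. Conclusions

We now state the main results. The initial state may be deterministic or uniformly random. It may also be prepared by another algorithm, for example by message passing.

**Theorem 1.6** (Energy bound for the Metropolis rule). *For every $\varepsilon>0$ there are $c,C$ with the following property. Suppose that $\alpha:\mathbb R\to(0,1]$ has a 1-Lipschitz logarithm, as is the case for $\alpha^{\rm M}$. If $X_0$ is the output of an algorithm with at most $cN$ queries, then*

$$\mathbb P\Big[\max_{t\le T}H(X_t)>N(\mathrm{ALG}+\varepsilon)\Big]\le\frac{CB^2T^2}N .$$

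**Theorem 1.7** (Energy bound for the heat-bath rule). *For every $\varepsilon>0$ there are $c,C$ with the following property. Suppose that $\alpha=\alpha^{\rm HB}$ and $B^2T\le cN/\log^2N$. If $X_0$ is the output of an algorithm with at most $cN$ queries, then*

$$\mathbb P\Big[\max_{t\le T}H(X_t)>N(\mathrm{ALG}+\varepsilon)\Big]\le\frac CN .$$

Thus, for bounded $B$, the threshold persists for $o(N^{3/2})$ Metropolis updates and for $cN^2/\log^2N$ heat-bath updates. As a consequence we obtain slow convergence from natural initial states. Let $\mu_\beta(x)\propto e^{\beta H(x)}$ be the Gibbs measure on $\Sigma$.

**Corollary 1.8.** *Suppose that $\mathrm{ALG}<\mathrm{OPT}$, fix $\beta>\log2/(\mathrm{OPT}-\mathrm{ALG})$, and let $X_0$ be independent of $G$. Let $T=o(\sqrt N)$ for the Metropolis rule, or $T=o(N/\log^2N)$ for the heat-bath rule. Then, at constant inverse temperature $\beta$,*

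$$\mathbb E\,\big\|\mathrm{Law}(X_T\mid G)-\mu_\beta\big\|_{\rm TV}\longrightarrow1\qquad\text{as }N\to\infty.$$

The proofs are given in Section 6.

**Remark 1.9.** The inverse temperature may grow like a power of $N$, but zero temperature is not covered. We do not claim that the time horizons are optimal, and the conjecture for arbitrary polynomial times remains open.

## 2. Dependence of acceptance on the current state

We first write the relevant quantities as linear functions of $G$. For a subspace $V\subseteq\mathbb R^N$, let

$$\mathbb H(V)=\bigoplus_{p=2}^PV^{\otimes p},\qquad\mathbb F(V)=\bigoplus_{p=2}^PV^{\otimes(p-1)},$$

and put $\mathbb H=\mathbb H(\mathbb R^N)$ and $\mathbb F=\mathbb F(\mathbb R^N)$. Then $G$ is a standard Gaussian vector in $\mathbb H$. With $\hat x=x/\sqrt N$, define

$$\Phi(x)=\bigoplus_p\sqrt{\xi_p}\,\hat x^{\otimes p}\in\mathbb H,\qquad\Psi(x)=\bigoplus_p\sqrt{p\,\xi_p}\,\hat x^{\otimes(p-1)}\in\mathbb F.$$

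For $u=(u_p)\in\mathbb F$ and $w\in\mathbb R^N$, we define $u\odot w\in\mathbb H$ as follows. Its component of degree $p$ is $p^{-1/2}$ times the sum of the $p$ tensors obtained by inserting $w$ into $u_p$ at each possible position. With this notation,

$$H(x)=\sqrt N\,\langle G,\Phi(x)\rangle,\qquad w\cdot\nabla H(x)=\langle G,\Psi(x)\odot w\rangle, \tag{2.1}$$

$$\langle\Psi(x),\Psi(z)\rangle=\xi'(\hat x\cdot\hat z),\qquad\langle\Phi(x),u\odot w\rangle=\langle\Psi(x),u\rangle\,(\hat x\cdot w). \tag{2.2}$$

Let $e_1,\ldots,e_N$ be the standard basis of $\mathbb R^N$. Let $\mathbb H_i\subseteq\mathbb H$ consist of the elements supported on index tuples that contain $i$ at least twice.

**Lemma 2.1.** *The following statements hold.*

1. *For $x,z\in\Sigma$, $\ |\Psi(x)-\Psi(z)|^2\le\xi''(1)|x-z|^2/N$.*
2. *For $u_i\in\mathbb F$ and $\rho_i\in\mathbb H_i$,*
$$\Big|\sum_iu_i\odot e_i\Big|^2\le P\sum_i|u_i|^2,\qquad\Big|\sum_i\rho_i\Big|^2\le P\sum_i|\rho_i|^2.$$
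3. *For $x\in\Sigma$ there are deterministic $\rho_i(x)\in\mathbb H_i$ with $|\rho_i(x)|^2\le C/N$ such that*
$$\Delta_i(x)=2x_i\,\big\langle G,\ \Psi(x)\odot e_i+\rho_i(x)\big\rangle. \tag{2.3}$$

*Proof.* (1) By (2.2), the left side equals $2\xi'(1)-2\xi'(\hat x\cdot\hat z)$. This is at most $2\xi''(1)(1-\hat x\cdot\hat z)=\xi''(1)|x-z|^2/N$.

(2) For a fixed degree and a fixed position of insertion, the terms belonging to different $i$ are orthogonal. The triangle inequality over the $p$ positions gives the first bound. The second holds because every index tuple occurs in at most $P$ of the spaces $\mathbb H_i$.

(3) A monomial that contains $x_i$ at most once contributes equally to $\Delta_i(x)$ and to $2x_i\partial_iH(x)$. In degree $p$ there are at most $CN^{p-2}$ other index tuples. Their coefficients in the difference are at most $CN^{-(p-1)/2}$ in absolute value. ∎

*Proof of Proposition 1.1.* Fix $x,z\in\Sigma$. By (2.1) and (2.3), the vector $D$ with entries $D_i=\Delta_i(x)-2x_i\partial_iH(z)$ is centered Gaussian. By Lemma 2.1, for $w\in\mathbb R^N$,

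$$\operatorname{Var}(w\cdot D)=4\Big|\sum_iw_ix_i\big[(\Psi(x)-\Psi(z))\odot e_i+\rho_i(x)\big]\Big|^2\le\sigma^2|w|^2,$$

where $\sigma^2=C_0(1+|x-z|^2)/N$ and $C_0$ depends only on $\xi$. Hence $\mathbb E\exp(|D|^2/4\sigma^2)\le2^{N/2}$. Summing over the $4^N$ pairs $(x,z)$ gives

$$\mathbb E\exp(NL/4C_0)\le 4^N2^{N/2}.$$

Jensen's inequality yields $\mathbb E[L]\le C$. The second assertion follows from the definition of $L$. ∎

*Proof of Proposition 1.2.* Write $\alpha=\alpha^{\rm HB}$. For real $u$ and complex $z$ with $|z-u|\le1$,

$$\operatorname{Re}(1+e^z)\ge1+e^{u-1}\cos1\ge(1+e^u)/6.$$

Cauchy's estimate and the symmetry $\alpha(-u)=1-\alpha(u)$ give

$$|\alpha^{(l)}(u)|\le6\,l!\,\min\big(\alpha(u),1-\alpha(u)\big),\qquad l\ge1. \tag{2.4}$$

We define

$$\alpha_v=\sum_{l=0}^{j-1}\frac{(-v/2)^l}{l!}\,\alpha^{(2l)}.$$

Since $(2l)!/l!\le(2l)^l$ and $lv\le1/8$, the term of index $l\ge1$ is bounded by $6\cdot8^{-l}\min(\alpha,1-\alpha)$. As $6\sum_{l\ge1}8^{-l}<1$, the function $\alpha_v$ takes values in $[0,1]$. By the heat equation and a telescoping sum,

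$$\frac d{dv}\,\mathbb E[\alpha_v(u+\sqrt vZ)]=\frac12\,\frac{(-v/2)^{j-1}}{(j-1)!}\,\mathbb E\big[\alpha^{(2j)}(u+\sqrt vZ)\big].$$

Integrating from $0$ to $v$ and using (2.4), we bound the error by $6(v/2)^j(2j)!/j!\le6(jv)^j\le 6\cdot 8^{-j}$. ∎

## 3. Decomposition of the energy along adaptive queries

In this section we express the energy of the output through independent Gaussian vectors, one for each query. Gaussian conditioning is familiar from the analysis of message passing [5] and from query bounds for random matrices [20]. Here we need an error estimate that remains useful when the number of queries is proportional to $N$.

Consider a $k$-query algorithm with $k\le N$. At the cost of one more query, we may assume that its output is $x=x_k$. We construct orthonormal vectors $v_1,\ldots,v_k\in\mathbb R^N$ and $u_1,\ldots,u_k\in\mathbb F$ recursively. Once $x_t$ has been chosen:

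- Choose $v_t$ so that $x_t\in V_t:=\operatorname{span}(v_1,\ldots,v_t)$.
- Choose $u_t\in\mathbb F(V_t)$ so that $\Psi(x_t)\in\operatorname{span}(u_1,\ldots,u_t)$.

Both choices are made by the Gram–Schmidt procedure. If $x_t\in V_{t-1}$, we take the next admissible $v_t$ by a fixed measurable rule. If $\Psi(x_t)$ lies in the span of the earlier $u_s$, we take $u_t=v_t^{\otimes(P-1)}$.

For $s,s'\le t$ and $w,w'\perp V_t$, the tensor $u_s\odot w$ has exactly one factor orthogonal to $V_t$ in each of its summands. Therefore

$$u_s\odot w\perp\mathbb H(V_t),\qquad\langle u_s\odot w,\,u_{s'}\odot w'\rangle=\delta_{ss'}\,w\cdot w'. \tag{3.1}$$

Define the subspaces

$$\mathcal M_t=\mathbb H(V_t)\oplus\bigoplus_{s\le t}\big(u_s\odot V_t^\perp\big),\qquad\mathcal N_t=\mathbb H(V_t)\ominus\Big(\mathbb H(V_{t-1})\oplus\operatorname{span}\{u_s\odot v_t:s<t\}\Big),$$

with $V_0=\{0\}$ and $\mathcal M_0=\{0\}$. Since $V_{t-1}^\perp=\mathbb Rv_t\oplus V_t^\perp$, we obtain the orthogonal decompositions

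$$\mathcal M_t=\mathcal M_{t-1}\oplus\mathcal N_t\oplus(u_t\odot V_t^\perp), \tag{3.2}$$

$$\mathbb H(V_k)=\bigoplus_{t\le k}\mathcal N_t\ \oplus\ \operatorname{span}\{u_s\odot v_t:s<t\le k\}. \tag{3.3}$$

The spanning vectors in (3.3) are orthonormal. We write $\Pi_{\mathcal S}$ for the orthogonal projection onto a subspace $\mathcal S$. By (2.1), $\Pi_{\mathcal M_t}G$ determines the answers to the first $t$ queries.

Define $g_t\in\mathbb R^N$ by

$$g_t\cdot w=\langle G,u_t\odot w\rangle\qquad\text{for }w\in V_t^\perp,$$

and give it an auxiliary independent standard Gaussian component in $V_t$. Let $\mathcal F_t$ be generated by the seed and by $\Pi_{\mathcal M_s}G$ and $g_s$ for $s\le t$. Then $x_t,v_t,u_t,\mathcal N_t$ and $\mathcal M_t$ are $\mathcal F_{t-1}$-measurable.

By induction, given $\mathcal F_{t-1}$, the projection of $G$ onto $\mathcal M_{t-1}^\perp$ is standard Gaussian. Hence (3.1) and (3.2) show that

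$$\text{given }\mathcal F_{t-1},\quad(\Pi_{\mathcal N_t}G,\,g_t)\ \text{ is standard Gaussian on }\mathcal N_t\times\mathbb R^N. \tag{3.4}$$

In particular, $g_1,\ldots,g_k$ are independent standard Gaussian vectors.

We describe the output $x$ by the coefficients

$$a_t=\langle\Psi(x),u_t\rangle,\qquad b_t=\hat x\cdot v_t.$$

They depend on the entire run of the algorithm, but they always belong to the deterministic set

$$\mathcal K=\Big\{(a,b)\in\mathbb R^k\times\mathbb R^k:\ |b|=1,\ \ |a|^2=\xi'(1),\ \ \sum_{s\le t}a_s^2\le\xi'\Big(\sum_{s\le t}b_s^2\Big)\text{ for all }t\Big\}.$$

Indeed, $x\in V_k$ and $\Psi(x)\in\operatorname{span}(u_1,\ldots,u_k)$, which gives the equalities. For the inequality, note that $u_1,\ldots,u_t\in\mathbb F(V_t)$ and $\Pi_{\mathbb F(V_t)}\Psi(x)=\Psi(\Pi_{V_t}x)$. Now apply Bessel's inequality and (2.2).

**Lemma 3.1** (Decomposition of the energy). *For every $r>0$, with probability at least $1-Ce^{Ck-r^2/2}$,*

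$$\Big|H(x)-\sum_{t\le k}a_t\,g_t\cdot x\Big|\le Cr\sqrt N .$$

*Proof.* Let $G^{\mathcal N}=\sum_t\Pi_{\mathcal N_t}G$. We expand $\Phi(x)\in\mathbb H(V_k)$ according to (3.3). By (2.2), its coefficient along $u_s\odot v_t$ is $a_sb_t$. Moreover, $\langle G,u_s\odot v_t\rangle=g_s\cdot v_t$ for $s<t$. Thus

$$\frac{H(x)}{\sqrt N}=\sum_{s}a_s\,g_s\cdot\hat x\ -\ \sum_{t\le s}a_sb_t\,(g_s\cdot v_t)\ +\ \langle G^{\mathcal N},\Phi(x)\rangle. \tag{3.5}$$

To bound the last two terms, let $A$ be a random tensor in $(\mathbb R^k)^{\otimes p}$ satisfying

$$\mathbb E\,e^{\langle A,w\rangle}\le e^{|w|^2/2}\qquad\text{for all deterministic }w. \tag{3.6}$$

Let $\|A\|$ be the maximum of $\langle A,w_1\otimes\cdots\otimes w_p\rangle$ over unit vectors $w_1,\dots,w_p$. The unit sphere has a $1/(2p)$-net with at most $(1+4p)^k$ points, and $\|A\|$ is at most twice the maximum over this net. Therefore

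$$\mathbb P[\|A\|>2r]\le(1+4p)^{pk}e^{-r^2/2}. \tag{3.7}$$

By (3.4), the variables $g_s\cdot v_t$ with $t\le s$ are independent and standard normal. So the triangular matrix that they form satisfies (3.6).

Next, identify $\mathbb R^k$ with $V_k$ through the basis $(v_t)$. For a deterministic $w\in\mathbb H(\mathbb R^k)$, let $\tilde w$ be its image in $\mathbb H(V_k)$. Since $\mathcal N_t\subseteq\mathbb H(V_t)$, the vector $\Pi_{\mathcal N_t}\tilde w$ is $\mathcal F_{t-1}$-measurable. Also, $\sum_t|\Pi_{\mathcal N_t}\tilde w|^2\le|w|^2$. By (3.4) and the exponential martingale,

$$\mathbb E\,e^{\langle G^{\mathcal N},\tilde w\rangle}\le e^{|w|^2/2}.$$

Hence each homogeneous component of $G^{\mathcal N}$, written in this basis, satisfies (3.6). Since $|a|^2=\xi'(1)$ and $|b|=1$, the assertion follows from (3.5) and (3.7). ∎

## 4. Upper bound for query algorithms

We now bound the main term in Lemma 3.1 by constructing a supermartingale. This is a finite-dimensional form of the stochastic control representation of the Parisi functional [2], and of the duality used for incremental message passing in [9]; see also [16]. The inequality in the definition of $\mathcal K$ takes the place of the variance constraint in [9].

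Fix a step function $\gamma$ and write $F=F_\gamma$.

**Lemma 4.1.** *Let $0\le\tau\le\tau'\le1$, $\ v=\xi'(\tau')-\xi'(\tau)$ and $\Gamma=\int_\tau^{\tau'}\xi''\gamma$. For all $y,m\in\mathbb R$,*

$$\mathbb E\big[F(\tau',y+\Gamma m+\sqrt v\,Z)\big]-\tfrac12\Gamma m^2\le F(\tau,y).$$

*Proof.* Suppose first that $\gamma\equiv\gamma_0$ on $[\tau,\tau')$, so that $\Gamma=\gamma_0v$. The case $\gamma_0=0$ is an identity. For $\gamma_0>0$, use the inequality

$$\log\mathbb E\,e^{f(Z)}\ge\mathbb E f(Z+h)-h^2/2$$

in (1.2), with $h=\gamma_0\sqrt v\,m$. The general case follows by iterating over the intervals on which $\gamma$ is constant. ∎

For deterministic $(a,b)\in\mathcal K$ and $0\le t\le k$, define $\tau_t\in[0,1]$ by $\xi'(\tau_t)=\sum_{s\le t}a_s^2$. Then $0=\tau_0\le\cdots\le\tau_k=1$. Put

$$\Gamma_t=\int_{\tau_{t-1}}^{\tau_t}\xi''\gamma,\qquad m_t=\sqrt N\sum_{s\le t}b_sv_s,\qquad y_t=\sum_{s\le t}(a_sg_s+\Gamma_sm_s),$$

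$$S_t(a,b)=\sum_{i=1}^NF\big(\tau_t,y_t(i)\big)-\frac12\sum_{s\le t}\Gamma_s|m_s|^2 .$$

The definition of $\mathcal K$ implies

$$|m_t|^2\ge N\tau_t. \tag{4.1}$$

**Lemma 4.2.** *For every deterministic $(a,b)\in\mathcal K$ and every $\delta>0$,*

$$\mathbb P\big[S_k(a,b)>N(F(0,0)+\delta)\big]\le\exp\big(-N\delta^2/2\xi'(1)\big).$$

*Proof.* The vector $m_t$ is $\mathcal F_{t-1}$-measurable. By (3.4) and Lemma 4.1, applied to each coordinate, $\mathbb E[S_t\mid\mathcal F_{t-1}]\le S_{t-1}$. Given $\mathcal F_{t-1}$, the variable $S_t$ is a $|a_t|\sqrt N$-Lipschitz function of $g_t$. Gaussian concentration gives, for $\kappa\ge0$,

$$\mathbb E\big[e^{\kappa(S_t-S_{t-1})}\mid\mathcal F_{t-1}\big]\le e^{\kappa^2Na_t^2/2}.$$

Since $S_0=NF(0,0)$ and $|a|^2=\xi'(1)$, the assertion follows from Markov's inequality. ∎

*Proof of Theorem 1.4.* Choose $\gamma$ with $\mathcal P(\gamma)\le\mathrm{ALG}+\varepsilon/4$. Let $\bar\Gamma=\int_0^1\xi''\gamma$, and choose $\eta\in(0,1)$ with $\eta(\bar\Gamma+3)\le\varepsilon/4$. The set $\mathcal K$ contains an $\eta$-net $\mathcal K_\eta$ with at most $(C/\eta)^{2k}$ points.

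If $k\le cN$ and $c$ is small enough, then the following three statements hold outside an event of probability $Ce^{-cN}$:

1. $S_k(a',b')\le N(F(0,0)+\varepsilon/4)$ for all $(a',b')\in\mathcal K_\eta$.
2. The $N\times k$ matrix with columns $g_t$ has operator norm at most $3\sqrt N$.
3. $H(x)\le\sum_ta_t\,g_t\cdot x+N\varepsilon/4$.

The first follows from Lemma 4.2 and a union bound. The second is the standard bound for Gaussian matrices. The third is Lemma 3.1 with $r$ a small multiple of $\varepsilon\sqrt N$.

Suppose that all three hold. Choose $(a',b')\in\mathcal K_\eta$ within distance $\eta$ of the coefficients $(a,b)$ of the output. Let $\tau_t,\Gamma_t,m_t,y_t$ be the quantities associated with $(a',b')$.

Since $|x-m_k|\le\eta\sqrt N$ and $m_k\cdot m_t=|m_t|^2\le N$, we have

$$x\cdot m_t\ge|m_t|^2-\eta N.$$

Since $x\in\Sigma$, we also have $\sum_i|y_k(i)|\ge x\cdot y_k$. Using (4.1), we obtain

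$$\begin{aligned}
S_k(a',b')&\ge\sum_ta_t'\,g_t\cdot x+\sum_t\Gamma_t\Big(x\cdot m_t-\frac12|m_t|^2\Big)\\
&\ge\sum_ta_t'\,g_t\cdot x+\frac N2\int_0^1\tau\xi''(\tau)\gamma(\tau)\,d\tau-\eta\bar\Gamma N .
\end{aligned}$$

By (2), replacing $a'$ with $a$ changes the first sum by at most $3\eta N$. Together with (1) and (3), this gives

$$H(x)\le N\big(\mathcal P(\gamma)+\varepsilon/2+\eta(\bar\Gamma+3)\big)\le N(\mathrm{ALG}+\varepsilon).\qquad∎$$

Applying the theorem to a constant output shows that $\mathrm{ALG}\ge0$.

## 5. Imitation of the heat-bath chain

To reach almost $N$ sweeps, we correct the outdated gradient by means of a very noisy copy of the disorder. Let $G''$ be an independent copy of $G$, let $\theta\in(0,1]$, and put

$$Y=G+\theta^{-1/2}G''.$$

We will see in Section 6 that knowledge of $Y$ is of little use for optimization when $\theta$ is small.

Fix $n\le2NT$ and $\beta_0,\ldots,\beta_{n-1}\in[0,B]$, and assume $T\le N$. In this section, $(X_m)_{0\le m\le n}$ is the discrete heat-bath chain that updates a uniformly chosen spin at inverse temperature $\beta_m$ in step $m$. Its initial state is a function of $G$ and an independent seed.

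Fix an integer $\ell$ with $1\le\ell\le N/4$, and set

$$\lambda=C_1\frac{(\ell+T)\log N}N,\qquad s^2=\frac{2\lambda}\theta,\qquad j=\lceil\log_2N\rceil,$$

where $C_1=C_1(\xi)$ is fixed in Lemma 5.1. We assume that

$$4B^2s^2\le1/(8j). \tag{5.1}$$

We define a process $(\tilde X_m)$ that has access only to $Y$ and to queries. Let $\tilde X_0=X_0$. Step $m$ consists of four parts.

1. If $\ell$ divides $m$, query at $\tilde X_m$. Let $r_m$ be the component of $\Psi(\tilde X_m)$ orthogonal to all $\Psi(z)$, where $z$ ranges over the points queried so far by this procedure.

2. Draw independently a uniform site $I_m$, a uniform variable $\mathcal U_m\in(0,1)$, and $\zeta_m\sim\mathrm{Bernoulli}(1/\ell)$. If $\zeta_m=1$, query at $\tilde X_m$.

3. Set
$$\phi_m=r_m\odot e_{I_m}+\rho_{I_m}(\tilde X_m).$$
If the Gram matrix of $\phi_0,\ldots,\phi_m$ has norm greater than $\lambda$, declare *failure* and replace this and all later $\phi$'s by $0$. Let $K_m$ be the resulting Gram matrix. Draw $\nu_m$ from the conditional law of the last coordinate of $\mathcal N(0,s^2I-\theta^{-1}K_m)$, given that the other coordinates equal $\nu_0,\ldots,\nu_{m-1}$.

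4. Compute
$$\hat\Delta_m=2\tilde X_m(I_m)\Big(\big\langle G,(\Psi(\tilde X_m)-r_m)\odot e_{I_m}\big\rangle+\langle Y,\phi_m\rangle+\nu_m\Big).$$
Flip spin $I_m$ if $\mathcal U_m\le\alpha_{v}(\beta_m\hat\Delta_m)$, where $\alpha_v$ is the function in Proposition 1.2 with $v=4\beta_m^2s^2$.

The first inner product in (4) is a known linear combination of query answers, by (2.1). By (2.3), as long as there is no failure,

$$\hat\Delta_m=\Delta_{I_m}(\tilde X_m)+2\tilde X_m(I_m)\,\epsilon_m,\qquad\text{where }\ \epsilon_m:=\theta^{-1/2}\langle G'',\phi_m\rangle+\nu_m. \tag{5.2}$$

The random queries in (2) keep the Gram matrix small. This use of sampling is related to online row sampling [6], and the proof below uses the trace method of [1].

**Lemma 5.1.** *If $C_1$ is large enough, the probability of failure is at most $2/N$.*

*Proof.* At step $m$, some state that differs from $\tilde X_m$ in at most $\ell$ spins has been queried. By Lemma 2.1(1),

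$$|r_m|^2\le R^2:=4\xi''(1)\ell/N.$$

The vectors $r_m$ with $\zeta_m=1$ are mutually orthogonal, because such a vector lies in the span that is projected out at all later steps. Hence

$$\sum_m\zeta_m\,r_mr_m^\top\preceq R^2I. \tag{5.3}$$

Fix a site $i$, and let $A_m=R^{-2}(\mathbf 1_{\{I_m=i\}}-\zeta_m)\,r_mr_m^\top$. Given the past, the vector $r_m$ is fixed. With $q=|r_m|^2/R^2\le1$, we have

$$\mathbb E\big[e^{q(\mathbf 1_{\{I_m=i\}}-\zeta_m)}\mid\text{past}\big]\le\Big(1+\frac{2q}N\Big)\Big(1-\frac q{2\ell}\Big)\le1,$$

since $\ell\le N/4$. Thus $\mathbb E[e^{A_m}\mid\text{past}]\preceq I$. The Golden–Thompson inequality $\operatorname{tr}e^{A+A'}\le\operatorname{tr}(e^Ae^{A'})$ gives, by induction,

$$\mathbb E\operatorname{tr}\exp\Big(\sum_mA_m\Big)\le\dim\mathbb F\le PN^{P-1}.$$

By Markov's inequality and (5.3), with probability at least $1-N^{-2}$,

$$\Big\|\sum_{m:I_m=i}r_mr_m^\top\Big\|\le R^2\big(1+\log(PN^{P+1})\big). \tag{5.4}$$

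The number $n_i$ of steps with $I_m=i$ satisfies $\mathbb E\,e^{n_i}\le e^{4T}$. So $n_i\le4T+2\log N$ with probability at least $1-N^{-2}$.

With probability at least $1-2/N$, both bounds hold for all $i$. In that case, Lemma 2.1(2),(3) show that the vectors $\phi_m$, before any replacement, satisfy

$$\Big|\sum_mw_m\phi_m\Big|^2\le2P\max_i\Big(\Big\|\sum_{m:I_m=i}r_mr_m^\top\Big\|+\frac{Cn_i}N\Big)|w|^2\le\lambda|w|^2$$

for all $w\in\mathbb R^n$, provided $C_1$ is large enough. Then no failure occurs. ∎

The purpose of the additional noise $\nu_m$ is to make the errors independent. Let $\omega$ denote the collection consisting of $G$, $X_0$ and all $I_m,\mathcal U_m,\zeta_m$.

**Lemma 5.2.** *The variables $\epsilon_0,\ldots,\epsilon_{n-1}$ are independent with law $\mathcal N(0,s^2)$, and they are independent of $\omega$.*

*Proof.* In (4) we have $\langle Y,\phi_m\rangle+\nu_m=\langle G,\phi_m\rangle+\epsilon_m$. By induction, $\phi_m$ is therefore a function of $\omega$ and $\epsilon_0,\ldots,\epsilon_{m-1}$. This remains true after a failure.

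Fix $\omega$. For $z\in\mathbb R^n$, let $A(z)$ be the matrix whose rows are the vectors $\phi_m$ obtained when $\epsilon=z$. Put

$$Q(z)=s^2I-\theta^{-1}A(z)A(z)^\top .$$

By the rule in (3), $Q(z)\succeq s^2I/2$. Let $\varphi_Q$ denote the density of $\mathcal N(0,Q)$. Multiplying the successive conditional densities of the $\nu_m$, we find that, given $\omega$ and $G''$, the density of $\epsilon$ at $z$ is

$$\varphi_{Q(z)}\big(z-\theta^{-1/2}A(z)G''\big).$$

We now integrate over $G''$ with $z$ fixed. The result is the Gaussian density with covariance $Q(z)+\theta^{-1}A(z)A(z)^\top=s^2I$, evaluated at $z$. It does not depend on $\omega$. ∎

**Proposition 5.3** (Accuracy of the imitation). *Under (5.1), the laws of $(G,X_0,\ldots,X_n)$ and $(G,\tilde X_0,\ldots,\tilde X_n)$ differ by at most $14/N$ in total variation.*

*Proof.* Let $(\bar X_m)$ start at $X_0$ and use the same variables $I_m,\mathcal U_m,\epsilon_m$ as $(\tilde X_m)$, but let it always decide on the basis of

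$$\Delta_{I_m}(\bar X_m)+2\bar X_m(I_m)\epsilon_m.$$

By (5.2) and Lemma 5.1, the two paths agree with probability at least $1-2/N$.

By Lemma 5.2, given $G$, the process $(\bar X_m)$ is a Markov chain. At the state $x$ it accepts a flip of spin $i$ with probability

$$\mathbb E\big[\alpha_v(\beta_m\Delta_i(x)+\sqrt v\,Z)\big],\qquad v=4\beta_m^2s^2 .$$

By (5.1) and Proposition 1.2, this differs from the heat-bath probability by at most $6\cdot8^{-j}\le6N^{-3}$.

Realize this Markov chain and $(X_m)$ with common sites and common uniform variables, as in [8]. While they agree, the probability of different decisions in one step is at most $6N^{-3}$. Since $n\le2N^2$, they agree throughout with probability at least $1-12/N$. ∎

## 6. Proof of the main results

We combine Theorem 1.4 with Proposition 1.1 for the Metropolis rule, and with Proposition 5.3 for the heat-bath rule. After enlarging $C$, we may assume that $N$ is large.

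*Proof of Theorem 1.6.* We may assume $BT\le\sqrt N$. Let $c_0$ be the constant $c$ in Theorem 1.4, and suppose that $X_0$ uses at most $c_0N/4$ queries.

The process does not change in law if we double the clock rates and replace $\alpha$ by $\alpha/2$. We do this and condition on the ring times. Outside an event of probability $e^{-N}$, their number is $n\le4NT$. We obtain a discrete chain $(X_m)_{0\le m\le n}$ with uniformly chosen sites $I_m$ and deterministic inverse temperatures $\beta_m\le B$.

Let $\ell=\lceil16T/c_0\rceil$. Define a second chain $(\tilde X_m)$ with the same initial state. In step $m$ it accepts the flip of spin $i=I_m$ with probability

$$\tfrac12\,\alpha\big(2\beta_m\tilde X_m(i)\,\partial_iH(z_m)\big),\qquad z_m=\tilde X_{\ell\lfloor m/\ell\rfloor}.$$

Each $\tilde X_m$ is the output of an algorithm with at most $c_0N/4+n/\ell+1\le c_0N$ queries.

Let $\mathbb P$ and $\tilde{\mathbb P}$ be the joint laws of the disorder, the sites and the path for the two chains. Let $E$ be the event that the energy exceeds $N(\mathrm{ALG}+\varepsilon)$ somewhere on the path. Theorem 1.4 gives

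$$\tilde{\mathbb P}[E]\le(n+1)Ce^{-c_0N}\le e^{-c_0N/2}. \tag{6.1}$$

The relative entropy between Bernoulli laws with parameters $p$ and $q$ is at most $\frac18(\operatorname{logit}p-\operatorname{logit}q)^2$. For $p,q\le1/2$, this is at most $\frac12(\log p-\log q)^2$.

Along any path, the current state $x$ and the last queried state $z$ satisfy $|x-z|^2\le4\ell$. The chain rule for relative entropy and Proposition 1.1 therefore give

$$\mathrm{KL}(\mathbb P\,\|\,\tilde{\mathbb P})\le n\cdot\frac{B^2(1+4\ell)}{2N}\,\mathbb E[L]\le CB^2T^2. \tag{6.2}$$

The assertion follows from (6.1), (6.2) and the entropy inequality

$$\mathbb P[E]\,\log\frac1{\tilde{\mathbb P}[E]}\le\mathrm{KL}(\mathbb P\,\|\,\tilde{\mathbb P})+\log2.\qquad∎$$

*Proof of Theorem 1.7.* Let $c_0$ be the constant $c$ in Theorem 1.4 with $\varepsilon$ replaced by $\varepsilon/2$. Suppose that $X_0$ uses at most $c_0N/4$ queries. Put $M=\sqrt{2\xi(1)(1+\log2)}$. A union bound gives

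$$\mathbb P\big[\max_\Sigma H>MN\big]\le e^{-N}. \tag{6.3}$$

Choose $\theta=\min(1,(\varepsilon/2M)^2)$ and $\ell=\lceil16T/c_0\rceil$. If $B^2T\le cN/\log^2N$ with $c$ small enough, then $T\le N$, $\ell\le N/4$, and (5.1) holds.

We condition on the ring times. Outside an event of probability $e^{-N/3}$, their number is $n\le2NT$. By Proposition 5.3, it is enough to prove the energy bound for $(\tilde X_m)$.

Gaussian regression on $Y$ gives

$$G=\sqrt{\frac\theta{1+\theta}}\;Y'+\frac1{\sqrt{1+\theta}}\;G',\qquad Y'=\sqrt{\frac\theta{1+\theta}}\;Y,$$

where $Y'$ and $G'$ are independent standard Gaussian vectors in $\mathbb H$. Let $H^{Y'}$ and $H'$ be the corresponding Hamiltonians (1.1). Given $Y$, a query to $H$ can be answered by a query to $H'$ at the same point. We may therefore regard $Y$ as part of the seed of an algorithm for $H'$.

Including the preparation of $X_0$, the number of queries is at most

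$$\frac{c_0N}4+\frac n\ell+1+\sum_m\zeta_m.$$

Since $n/\ell\le c_0N/8$, a Chernoff bound shows that this is at most $c_0N$, except with probability exponentially small in $N$. We condition on $(\zeta_m)$ and apply Theorem 1.4 to $H'$ and to each of the $n+1$ outputs $\tilde X_m$. We also apply (6.3) to $H^{Y'}$. Since $\mathrm{ALG}\ge0$, we conclude that, except with exponentially small probability,

$$\max_{m\le n}H(\tilde X_m)\le\sqrt\theta\,MN+N(\mathrm{ALG}+\varepsilon/2)\le N(\mathrm{ALG}+\varepsilon).\qquad∎$$

*Proof of Corollary 1.8.* Choose $\varepsilon>0$ with $\beta(\mathrm{OPT}-\mathrm{ALG}-2\varepsilon)>\log2$, and let

$$A=\{x\in\Sigma:H(x)\le N(\mathrm{ALG}+\varepsilon)\}.$$

With probability tending to one, $\max_\Sigma H\ge N(\mathrm{OPT}-\varepsilon)$. On this event,

$$\mu_\beta(A)\le2^Ne^{-\beta N(\mathrm{OPT}-\mathrm{ALG}-2\varepsilon)}\longrightarrow0.$$

By Theorem 1.6 or Theorem 1.7, respectively, $\mathbb P[X_T\in A]\to1$. ∎
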